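\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\VV}{\mathcal V}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\bT}{\mathbf T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Chertkov--Lebedev laws for a randomly stirred\\ Navier--Stokes flow with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a passive scalar carried by a solution of the 2D Navier--Stokes system in a bounded domain with no-slip walls. The viscosity and the deterministic force are arbitrary. The random force may be arbitrarily weak and act in an arbitrarily small region. We prove that the scalar is mixed at the rate $t^{-1/2+\e}$ in mean square and that, for diffusivity $\kappa>0$, its dissipation time is at most $C\kappa^{-1/2}|\ln\kappa|^3$. We also show that, in every domain and for every viscosity, neither exponent can be improved within this class of forces. These are the exponents predicted by Chertkov and Lebedev.

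\medskip\noindent
{\bf AMS subject classifications:} 35Q30, 35R60, 37A25, 76F25, 93B07

\smallskip\noindent
{\bf Keywords:} Navier--Stokes system, passive scalar, no-slip wall, algebraic mixing, enhanced dissipation, unique continuation
\end{abstract}

\tableofcontents

\section{Introduction}
The time needed to homogenise a dye in a stirred vessel is determined by the fluid next to the wall. At a distance $y$ from the wall, the normal velocity is of order $y^2$, so that $1/y$ changes by a bounded amount per unit time. If these changes resemble a random walk, a layer of width $t^{-1/2}$ is still unmixed at time~$t$. Molecular diffusion crosses a layer of width $\delta$ in time $\delta^2/\kappa$, and it takes over when $\delta=\kappa^{1/4}$. The dye should therefore disappear on the time scale $\kappa^{-1/2}$. Chertkov and Lebedev~\cite{CL} derived these laws in 2003 for a Gaussian, white-in-time model velocity in a disc, and argued that they hold for typical chaotic flows in a closed vessel. See~\cite{LT,SH,G} for further theory, simulations, and experiments.

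We consider this question for solutions of the equations of motion. Let $D\subset\R^2$ be a bounded connected domain with smooth boundary. The velocity~$u$ and the scalar~$\theta$ satisfy
\begin{align}
\p_tu+\langle u,\nabla\rangle u-\nu\Delta u+\nabla p&=h+\eta,\quad \diver u=0,\quad u|_{\p D}=0,\label{NS}\\
\p_t\theta+\langle u,\nabla\rangle\theta&=\kappa\Delta\theta,\quad \theta(0)=\theta_0.\label{AD}
\end{align}
Here $\nu>0$, the force $h\in C^\infty(\R\times\overline D,\R^2)$ is deterministic and $1$-periodic in time, and $\theta_0$ has zero mean. For $\kappa>0$, we impose the Neumann condition on~$\theta$. The noise is
\begin{equation}\label{eta}
\eta(t,x)=\sum_{k\ge1}\eta_k(t-k+1,x),
\end{equation}
where $\eta_k$ are i.i.d.\ random fields with the following properties (see Hypothesis~(D) in Section~\ref{s3}).
\begin{description}
\item[\underline{\rm Localisation}] They vanish outside a cylinder $Q=(a,b)\times\omega$, where $0<a<b<1$ and $\omega\Subset D$ is a non-empty open set.
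\item[\underline{\rm Regularity}] They are bounded in each space $C^m$.
\item[\underline{\rm Non-degeneracy}] They are series in a complete system of functions on~$Q$, whose coefficients are independent and have regular densities.
\end{description}

\begin{mt}
For $\kappa=0$, any initial velocity, any bounded $\theta_0$, and any $\e>0$, the correlation of $\theta(n)$ with a bounded observable is $O(n^{-1/2+\e})$ in mean square, uniformly over observables bounded by~$1$. For small $\kappa>0$, the dissipation time is at most $C\kappa^{-1/2}|\ln\kappa|^3$. For any $D$ and $\nu$, there are forces $h$ and $\eta$ for which the lower bounds $cn^{-1/2}$ and $c\kappa^{-1/2}$ hold.
\end{mt}

The starting point is an idea of F\"oldes and Shirikyan~\cite{FS}. In their study of Rayleigh--B\'enard convection forced near the bottom, they showed by duality and the Carleman estimates of Fabre and Lebeau~\cite{FL} that a localised noise controls the whole linearised coupled system. We apply this idea to the fluid coupled with two particles. The dual equation then has singular sources on the particle paths. We prove unique continuation also for the {\it limits\/} of these sources as the particles collide or reach the wall. This gives control bounds that are uniform up to the wall, and the exponents follow from that uniformity.

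Rigorous results on scalar mixing by random Navier--Stokes flows concern the torus, where the rate is exponential. Bedrossian, Blumenthal, and Punshon-Smith~\cite{BBPS1,BBPS2} proved mixing and enhanced dissipation for non-degenerate white noise, using the two-point motion as in~\cite{DKK}. Cooperman and Rowan~\cite{CR} proved mixing for degenerate white noise, and Agresti, Cooperman, and Flynn~\cite{ACF} treated mollified white noise. For bounded degenerate noise, Nersesyan, Zhang, and Zhou~\cite{NZZ} obtained Lagrangian chaos; their proof also involves a dual system with a singular source. In bounded domains with localised noise, the papers~\cite{Sh,LXZ} establish ergodicity of the velocity. To our knowledge, no rate of scalar mixing or of enhanced dissipation was known for~\eqref{NS}--\eqref{eta} with no-slip walls.

Several tools are borrowed. Gradient estimates based on approximate control go back to~\cite{HM}; see~\cite{Sh,KNS} for the control approach with bounded noise, and~\cite{BE} for the formulation as a reverse Poincar\'e inequality. Weak Poincar\'e inequalities are a classical source of algebraic rates~\cite{RW}, and hypocoercive energies were used for a two-point motion in~\cite{NFS}. The general passage from mixing to dissipation in~\cite{CDE} loses a power of~$\kappa$, so we use a different argument.

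Section~\ref{s2} introduces the flow and a norm adapted to pairs of particles. The results are stated in Section~\ref{s3} and reduced to a control problem in Section~\ref{s4}. That problem is solved in Section~\ref{s5}. Auxiliary estimates are proved in the appendix.

\subsubsection*{Notation and conventions}
We write $\langle\cdot,\cdot\rangle$ for the Euclidean and $L^2$ inner products, $\|\cdot\|$ for the $L^2$ norm, and $\|\cdot\|_p$ for the $L^p$ norm. We also use the following notation.
\begin{itemize}
\item $\VV$ is the space of divergence-free fields in $C^\infty(\overline D,\R^2)$ vanishing on~$\p D$, and $H$ is its closure in~$L^2$. Every $w\in\VV$ equals $\nabla^\bot\Psi$, where $\Psi$ is locally constant on~$\p D$.
\item $L^2_0$ is the space of functions in $L^2(D)$ with zero mean, and $H^{-1}$ is the dual of $H^1(D)$.
\item $D_r=\{x\in D:\operatorname{dist}(x,\p D)>r\}$ and $L_r=D\setminus D_r$. The function $d\in C^\infty(\overline D)$ is positive in~$D$ and equals $\operatorname{dist}(\cdot,\p D)$ near~$\p D$. Near the wall, we use the arc length~$s$ and $y=d(x)$ as coordinates.
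\item $Z=D\times D$. For $z=(x,x')$, we set $w(z)=(w(x),w(x'))$, and similarly for maps. A function on~$Z$ is {\it centred\/} if its integral in either variable vanishes identically.
\item Constants $C,c>0$ may depend on $D,\nu,h$, the law of the noise, the radius~$R$ below, and the exponents $p,\e$. They do not depend on $u_0,\kappa,\delta,n$.
\end{itemize}

\section{Velocity field and two-point motion}\label{s2}
\subsection{Regularity of the resolving operator}
Set $\tau=(1-b)/2$. We start the fluid slightly before the scalar, with $u(-\tau)=u_0\in H$, so that the velocity is smooth for $t\ge0$. Let $\KK$ be a set of forces supported in $\overline Q$ and bounded in each~$C^m$, and let $\eta_k\in\KK$. The vectors $u_k=u(k-\tau)$ satisfy $u_k=S(u_{k-1},\eta_k)$, and $u|_{[k-1,k]}$ depends only on $(u_{k-1},\eta_k)$. By the energy inequality, the closed ball $B\subset H$ of any sufficiently large radius~$R$ is invariant. We fix such a ball.

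We use the standard smoothing property of the 2D Navier--Stokes system and its linearisations (cf.~\cite{T}).
\begin{itemize}
\item[\bf(R)] For any $m$ there is $m'$ such that the map $(u_0,\eta_1)\mapsto u|_{[0,1]}$ is of class $C^2$ from $H\times\{\eta_1\in C^{m'}:\operatorname{supp}\eta_1\subset\overline Q\}$ to $C^m([0,1]\times\overline D)$. The map and its first two derivatives are bounded on bounded sets.
\end{itemize}
Let $\varphi_t$ be the flow of~$u$, with $\varphi_0=\mathrm{Id}$. It preserves area and fixes the points of~$\p D$. The pull-back $\varphi_t^*w=(D\varphi_t)^{-1}w\circ\varphi_t$ preserves~$\VV$ and takes $\nabla^\bot\Psi$ to $\nabla^\bot(\Psi\circ\varphi_t)$. The linearised problem is
\begin{equation}\label{lin}
\begin{gathered}
Lv+\nabla p=\zeta,\quad \diver v=0,\quad v|_{\p D}=0,\quad v(-\tau)=v_0,\\
Lv:=\p_tv-\nu\Delta v+\langle u,\nabla\rangle v+\langle v,\nabla\rangle u.
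\end{gathered}
\end{equation}
The variations of $u_1$ and $\varphi_1$ in the direction $(v_0,\zeta)$ are $V$ and $(D\varphi_1)W$, where
\begin{equation}\label{VW}
V=v(1-\tau),\qquad W=\int_0^1\varphi_t^*v(t)\dd t\in\VV .
\end{equation}

\subsection{A norm for pairs of particles}
For $z\in Z$, let $T_z=\{w(z):w\in\VV\}\subset\R^4$, with the norm
$$
|f|_z=\inf\{\|w\|_{C^7}:w\in\VV,\ w(z)=f\}.
$$
Its dual consists of the {\it two-point functionals\/} $\ell(w)=\langle P,w(z)\rangle$, $P\in\R^4$, with the norm $\|\ell\|=\sup\{|\ell(w)|:\|w\|_{C^7}\le1\}$. For $F\in C^1(\overline Z)$, we denote by $|\nabla F|_*(z)$ the norm of the functional with $P=\nabla F(z)$, and set $[F]_p=\bigl\||\nabla F|_*\bigr\|_p$.

\begin{lemma}\label{l-finite}
There is a finite-dimensional space $\VV_0\subset\VV$ such that $\|\ell\|\le C\|\ell|_{\VV_0}\|$ for all two-point functionals, with $C$ independent of~$z$.
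\end{lemma}
\begin{proof}
Take smooth functions $\chi_i$ equal to~$1$ near the $i$th component of~$\p D$ and to~$0$ near the others. The stream function of $w\in\VV$ can be written as $\sum c_i\chi_i+d^2g$, where $\sum|c_i|+\|g\|_{C^6}\le C\|w\|_{C^7}$. Extend $g$ to a square. Replace it by its tensor Hermite interpolant, with nodes $x_j,x_j,x_j',x_j'$ in the $j$th variable. This polynomial has degree at most three in each variable and has the same value and gradient as~$g$ at $x$ and~$x'$. Its coefficients are bounded in terms of divided differences, and hence by $C\|g\|_{C^6}$. The resulting field lies in a fixed finite-dimensional space and equals $w$ at~$z$.
\end{proof}

The next result, proved in Section~\ref{a1}, accounts for the geometry of the wall.

\begin{proposition}\label{p-poinc}
For $1<p\le2$, there are $C,\delta_0>0$ such that, for any centred $F\in C^1(\overline Z)$ and $0<\delta\le r\le\delta_0$,
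\begin{align}
\|F\|_{L^p((L_r\setminus L_\delta)\times D)}&\le C\bigl(\delta^{-1}[F]_p+r^{1/p}\|F\|_p\bigr),\label{P1}\\
\|F\|_p&\le C\bigl(\delta^{-1}[F]_p+\|F\|_{L^p(L_\delta\times L_\delta)}\bigr).\label{P2}
\end{align}
\end{proposition}

\section{Main results}\label{s3}
We impose the following hypothesis on the noise.
\begin{itemize}
\item[\bf(D)] {\sl We have $\eta_k=\sum_{j\ge1}\xi_{jk}e_j$. The smooth fields $e_j$ are supported in~$\overline Q$, and $\sum_j\|e_j\|_{C^m}<\infty$ for every~$m$. Each element of $C_0^\infty(Q,\R^2)$ is a $C^\infty$ limit of their linear combinations. The variables $\xi_{jk}$ are independent, with densities $\rho_j\in C^1(\R)$ supported in $[-1,1]$ such that $\int_{\{\rho_j>0\}}|\rho_j'/\rho_j|^q\rho_j<\infty$ for all $q<\infty$.}
\end{itemize}
For example, $e_j$ can be small multiples of trigonometric functions, multiplied by a cut-off that is positive on~$Q$, and $\rho_j(r)$ can be $c\exp(-1/(1-r^2))$. The hypothesis is preserved when $\eta$ is multiplied by a non-zero constant. We parametrise $\KK$ by $\xi\in[-1,1]^{\mathbb N}$ and write $\p_j=\p/\p\xi_j$.

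Let $U_t^\kappa$ be the resolving operator of~\eqref{AD}, and let $\|U_t^\kappa\|$ be its norm on~$L_0^2$. The {\it dissipation time\/} is
$$
t_\kappa=\inf\{t>0:\E\|U_t^\kappa\|\le1/2\}.
$$

\begin{theorem}\label{t1}
Under Hypothesis~{\rm(D)}, the following assertions hold uniformly in $u_0\in B$.
\begin{description}
\item[Algebraic mixing.] Let $\kappa=0$ and $\e>0$. For $\theta_0\in L_0^2\cap L^\infty$, $g\in L^\infty$, integer $n\ge1$, and real $t\ge1$,
\begin{align}
\E\langle\theta(n),g\rangle^2&\le Cn^{-1+\e}\|\theta_0\|_\infty^2\|g\|_\infty^2,\label{mix}\\
\E\|\theta(t)\|_{H^{-1}}^2&\le Ct^{-1+\e}\|\theta_0\|_\infty^2.\label{mixH}
\end{align}
\item[Enhanced dissipation.] For sufficiently small $\kappa>0$ and all $t\ge0$,
\begin{equation}\label{diss}
\E\|U_t^\kappa\|^2\le\kappa^{-1/2}\exp\bigl(-c\,\kappa^{1/2}|\ln\kappa|^{-2}\,t\bigr).
\end{equation}
In particular, $t_\kappa\le C\kappa^{-1/2}|\ln\kappa|^3$ and, almost surely,
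$$
\limsup_{t\to\infty}t^{-1}\ln\|U_t^\kappa\|\le-c\,\kappa^{1/2}|\ln\kappa|^{-2}.
$$
\end{description}
\end{theorem}

This theorem does not require the velocity to be ergodic. The lower bounds use a condition on the mean flow.
\begin{itemize}
\item[\bf(W)] {\sl The chain $\{u_k\}$ has a stationary measure $\mu$ on~$B$, and there is a summable sequence $\gamma_k$ such that $|\E f(u_k)-\int f\dd\mu|\le\gamma_k\operatorname{Lip}(f)$ for all $u_0\in B$ and Lipschitz $f:B\to\R$. On some component $\Gamma$ of~$\p D$, the vorticity of the mean flow $\bar u=\int_B\bigl(\E\int_0^1u(t)\dd t\bigr)\mu(\mathrm du_0)$ either has no zeros or vanishes identically.}
\end{itemize}

\begin{theorem}\label{t2}
Suppose {\rm(D)} and {\rm(W)} hold. Then $t_\kappa\ge c\kappa^{-1/2}$ for small $\kappa>0$. If $\kappa=0$ and $\theta_0\in L_0^2\cap L^\infty$ equals~$1$ near~$\Gamma$, then there are functions $g_n$ with $0\le g_n\le1$ and a number $c=c(\theta_0)>0$ such that $\E\langle\theta(n),g_n\rangle\ge cn^{-1/2}$ for large~$n$.

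Moreover, for any $D$ and $\nu$ there is $h$ such that {\rm(W)} holds for every sufficiently small multiple of a noise satisfying~{\rm(D)}.
\end{theorem}

Thus, under~(W), we have $t_\kappa=\kappa^{-1/2+o(1)}$, and the exponent in~\eqref{mix} is optimal. We do not remove the $\e$ or the logarithms, and we claim no lower bound without~(W). A mean flow that separates from the wall is expected to empty the layer faster.

The proof of Theorem~\ref{t1} has three ingredients:
\begin{itemize}
\item[\bf(a)] {\sl controllability of the linearised fluid with two particles, uniformly in the norms $|\cdot|_z$};
\item[\bf(b)] {\sl the resulting bound for the gradient of a correlation function by the loss of its norm in one step};
\item[\bf(c)] {\sl Proposition~\ref{p-poinc}, which converts this bound into decay}.
\end{itemize}

\section{Proof of the decay estimates}\label{s4}
\subsection{Reduction to a control problem}
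For $\alpha\in\R^N$, let $V(v_0,\alpha)$ and $W(v_0,\alpha)$ be given by~\eqref{VW} with $\zeta=\sum_{j\le N}\alpha_je_j$. They also depend on $u_0$ and~$\xi$. The following result is proved in Section~\ref{s5}.

\begin{proposition}\label{p-control}
There are $N$ and $C$ with the following property. For any $u_0\in B$, $z\in Z$, $v_0\in H$, and $w_0\in\VV$ with $\|v_0\|\le1$ and $\|w_0\|_{C^7}\le1$, there is a continuous map $\alpha:[-1,1]^{\mathbb N}\to\R^N$, of class $C^1$ in $\xi_1,\dots,\xi_N$, such that for all $\xi$ and $j\le N$
\begin{equation}\label{control}
|\alpha|+|\p_j\alpha|\le C,\qquad \|V(v_0,\alpha)\|\le\tfrac12,\qquad \bigl(w_0+W(v_0,\alpha)\bigr)(z)=0.
\end{equation}
\end{proposition}

Let $\CC$ be the space of functions $F\in C^1(H\times\overline Z)$ that are bounded, together with their derivatives, on bounded sets. By~(R), it is preserved by the Markov operator
$$
PF(u_0,z)=\E F(u_1,\varphi_1(z)).
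$$
We write $F(u)$ for $F(u,\cdot)$, and $\|\nabla_uF(u)\|_p$ for the norm in $L^p(Z,H)$.

\begin{proposition}\label{p-energy}
For $1<p\le2$, there is $A>0$ such that, for $F\in\CC$ and $u_0\in B$,
\begin{multline}\label{energy}
\|\nabla_uPF(u_0)\|_p^2+[PF(u_0)]_p^2\\
\le A\bigl(\E\|F(u_1)\|_p^2-\|PF(u_0)\|_p^2\bigr)+\tfrac12\E\|\nabla_uF(u_1)\|_p^2 .
\end{multline}
\end{proposition}
\begin{proof}
Set $G=F(u_1,\varphi_1(z))$, a function of $(u_0,z,\xi)$. By~\eqref{VW} and~\eqref{control}, its derivative in the direction $(v_0,w_0(z),\alpha)$ is $\langle\nabla_uF,V(v_0,\alpha)\rangle$. Integration by parts gives
\begin{equation}\label{ibp}
\E\,\alpha_j\p_jG=-\E\Bigl[(G-\E G)\Bigl(\p_j\alpha_j+\alpha_j\frac{\rho_j'}{\rho_j}(\xi_j)\Bigr)\Bigr].
\end{equation}
Use H\"older's inequality and take the supremum over $v_0$ and~$w_0$. At each point $(u_0,z)$, we obtain
$$
\|\nabla_uPF\|+|\nabla PF|_*\le C\bigl(\E|G-\E G|^p\bigr)^{1/p}+\tfrac12\E\|\nabla_uF(u_1,\varphi_1(z))\|.
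$$
Take the $L^p(Z)$ norm and square it. The flow preserves area, and $\|f\|_p^2+\|g\|_p^2\le\|f+g\|_p^2$ for $f,g\ge0$. It therefore remains to bound $|||G-\E G|||^2$, where $|||\cdot|||$ is the $L^p$ norm in $(\xi,z)$.

The uniform convexity inequality~\cite{BCL} states that
$$
|||f+g|||^2+|||f-g|||^2\ge2|||f|||^2+2(p-1)|||g|||^2.
$$
Apply it to $f=\frac12(G+\E G)$ and $g=\frac12(G-\E G)$. Since $|||f|||\ge|||\E G|||$, we get
$$
\tfrac{p-1}2|||G-\E G|||^2\le|||G|||^2-|||\E G|||^2\le\E\|F(u_1)\|_p^2-\|PF(u_0)\|_p^2.\qedhere
$$
\end{proof}

\subsection{Algebraic mixing}
To prove~\eqref{mix}, we can assume that $g$ is smooth, has zero mean, and satisfies $|g|\le1$. The functions
$$
F_n(u_0,x,x')=P^n(g\otimes g)=\E\,g(\varphi_n(x))g(\varphi_n(x'))
$$
are centred for each $u_0$, and $|F_n|\le1$. Fix $p\in(1,2]$ and set
$$
E_n(u)=2A\|F_n(u)\|_p^2+\|\nabla_uF_n(u)\|_p^2,\qquad \bar E_n=\sup_BE_n .
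$$
Then $\bar E_0\le C$, because $F_0$ does not depend on~$u$. Inequalities~\eqref{energy} and~\eqref{P2} give, on~$B$,
\begin{gather*}
E_{n+1}+\|\nabla_uF_{n+1}\|_p^2+[F_{n+1}]_p^2\le\bar E_n,\\
E_{n+1}\le C\delta^{-2}\bigl(\|\nabla_uF_{n+1}\|_p^2+[F_{n+1}]_p^2\bigr)+C\delta^{4/p}.
\end{gather*}
Hence $(1+c\delta^2)\bar E_{n+1}\le\bar E_n+C\delta^{2+4/p}$, so that $\bar E_n\le C(e^{-c\delta^2n}+\delta^{4/p})$. For large~$n$, choose $\delta^2$ to be a large multiple of $n^{-1}\ln n$. This gives
$$
\E\langle\theta(n),g\rangle^2=\langle\theta_0\otimes\theta_0,F_n(u_0)\rangle\le C\|\theta_0\|_\infty^2(n^{-1}\ln n)^{1/p}.
$$
Taking $p$ close to~$1$, we obtain~\eqref{mix}.

Extend $\theta(n)$ by zero to a large square and denote by $\hat\theta_k$ its Fourier coefficients. Then $\|\theta(n)\|_{H^{-1}}^2\le C\sum_k(1+|k|^2)^{-1}|\hat\theta_k|^2$. Use~\eqref{mix} for $|k|\le n$ and conservation of the $L^2$ norm for $|k|>n$. This proves~\eqref{mixH} at integer times. It extends to all times because the flow over a unit interval is uniformly bi-Lipschitz.

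\subsection{Enhanced dissipation}
Let $T=(U_1^\kappa)^*$, a function of $(u_0,\eta_1)$, and let $T^0g=g\circ\varphi_1$. The operators $\bT=T\otimes T$ and $\bT^0=T^0\otimes T^0$ act on centred functions in $L^2(Z)$. The first is a contraction and the second is an isometry. In Section~\ref{a2} we prove the estimates
\begin{gather}
\kappa\|\nabla\bT f\|^2\le C(\|f\|^2-\|\bT f\|^2),\label{T1}\\
\|(\bT-\bT^0)f\|^2\le C\kappa\|\nabla f\|^2,\qquad \|D_{(u_0,\eta_1)}\bT\|\le C\kappa^{-1/2}.\label{T2}
\end{gather}
Inequality~\eqref{T1} also holds for $T$ and $U_1^\kappa$.

Fix $g\in L_0^2$ with $\|g\|=1$. We now define
$$
F_0=g\otimes g,\qquad F_{n+1}(u_0)=\E\,\bT F_n(u_1),\qquad a_n=\sup_B\|F_n\|^2\le1.
$$
By the Markov property, $\E\langle U_n^\kappa f,g\rangle^2=\langle f\otimes f,F_n(u_0)\rangle$. We estimate $a_n$ by comparison with the non-diffusive evolution over blocks of
$$
m=\lceil36\log_2(1/\kappa)\rceil
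$$
steps. All the errors will be bounded by the loss of norm.

\smallskip
{\it Step~1: A rough bound in~$u$.} Let $b_n$ be the supremum over~$B$ of the operator norm of $D_uF_n$. Apply Proposition~\ref{p-control} with $w_0=0$ and any~$z$. By~\eqref{T2}, the derivative of $G=\bT F_n(u_1)$ in the direction $(v_0,\alpha)$ has norm at most $C\kappa^{-1/2}+b_n/2$. By~\eqref{ibp}, $\|\E\,\alpha_j\p_jG\|\le C$. Hence $b_{n+1}\le C\kappa^{-1/2}+b_n/2$. Since $b_0=0$, we get $b_n\le C\kappa^{-1/2}$.

\smallskip
{\it Step~2: Comparison of the evolutions.} For $j\ge1$, set
$$
\Delta_j(u_0)=\E\|F_{j-1}(u_1)\|^2-\|F_j(u_0)\|^2.
$$
This quantity is the sum of $\E(\|F_{j-1}(u_1)\|^2-\|\bT F_{j-1}(u_1)\|^2)$ and the variance of $\bT F_{j-1}(u_1)$. Therefore, by~\eqref{T1} and Jensen's inequality,
\begin{equation}\label{loss}
\kappa\|\nabla F_j(u_0)\|^2+\E\|\bT F_{j-1}(u_1)-F_j(u_0)\|^2\le C\Delta_j(u_0).
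\end{equation}
Fix $n\ge1$ and $u_0\in B$, and write $F=F_{n+m}(u_0)$. Telescoping gives
\begin{equation}\label{total}
\Sigma:=\sum_{k=0}^m\E\Delta_{n+m-k}(u_k)\le a_{n-1}-\|F\|^2.
\end{equation}
Let $\bT_k^0$ be the operator $\bT^0$ for the $k$th step, and set $\Phi_k=\bT_1^0\cdots\bT_k^0$. Then
$$
\Phi_mF_n(u_m)-F=\sum_{k=1}^m\Phi_{k-1}\bigl[\bT_k^0F_{n+m-k}(u_k)-F_{n+m-k+1}(u_{k-1})\bigr].
$$
By~\eqref{T2} and~\eqref{loss}, the mean square of the $k$th term is at most
$$
C\,\E\Delta_{n+m-k}(u_k)+C\,\E\Delta_{n+m-k+1}(u_{k-1}).
$$
Thus $\E\|\Phi_mF_n(u_m)-F\|^2\le Cm\Sigma$.

\smallskip
{\it Step~3: Application of~\eqref{energy}.} Let $\pi_\lambda$ be the projection in $L_0^2$ to the Neumann eigenfunctions with eigenvalues at most~$\lambda$. Its rank is at most $C\lambda$. Set $K_0=(\pi_\lambda\otimes\pi_\lambda)F_n$ with $\lambda=\kappa^{-12}$. Then $K_0\in\CC$. By~\eqref{loss} and Step~1, we have on~$B$
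$$
\|K_0-F_n\|^2\le C\kappa^{11},\qquad \|\nabla_uK_0\|_2^2\le C\lambda^2b_n^2\le C\kappa^{-25}.
$$
Let $K=P^mK_0(u_0)=\E\,\Phi_mK_0(u_m)$, which is centred, and let $\sigma^2=m\Sigma+\kappa^{11}$. By Step~2, $\E\|\Phi_mK_0(u_m)-F\|^2\le C\sigma^2$. Decomposing this expectation into bias and variance, we get
\begin{equation}\label{KF}
\|K-F\|^2+\bigl(\E\|K_0(u_m)\|^2-\|K\|^2\bigr)\le C\sigma^2.
\end{equation}
Now iterate~\eqref{energy} $m$ times with $p=2$. The brackets on its right-hand side are non-negative, and their expectations add up to the bracket in~\eqref{KF}. Hence
\begin{equation}\label{gradK}
[K]_2^2\le C\sigma^2+C2^{-m}\kappa^{-25}\le C\sigma^2.
\end{equation}

\smallskip
{\it Step~4: The diffusive layer.} Take $\delta=\kappa^{1/4}$. Integration along normals gives
$$
\|F\|_{L^2(L_\delta\times D)}\le C\delta\|\nabla F\|+C\|F\|_{L^2((L_{2\delta}\setminus L_\delta)\times D)}.
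$$
By~\eqref{loss}, the first term is at most $C\delta\kappa^{-1/2}\sigma=C\delta^{-1}\sigma$. Using~\eqref{KF}, \eqref{gradK}, and~\eqref{P1} with $r=2\delta$, we obtain
$$
\|K\|_{L^2(L_\delta\times D)}\le C\delta^{-1}\sigma+C\delta^{1/2}\|K\|.
$$
Substitute this into~\eqref{P2}. For small~$\kappa$, the last term is absorbed, and we get $\|K\|\le C\delta^{-1}\sigma$. Thus $\|F\|^2\le C\kappa^{-1/2}\sigma^2$. In view of~\eqref{total},
$$
(1+\gamma)a_{n+m}\le a_{n-1}+\kappa^{11},\qquad\gamma:=c\kappa^{1/2}/m.
$$
After $\lceil20\gamma^{-1}|\ln\kappa|\rceil$ iterations, we find that $a_{n_*}\le2\kappa^{10}$ for an integer $n_*\le C\kappa^{-1/2}|\ln\kappa|^3$ independent of~$g$.

\smallskip
{\it Step~5: The operator norm.} Write $U=U_{n_*}^\kappa$ and $\pi=\pi_{\kappa^{-2}}$. We have proved that $\E\langle Uf,g\rangle^2\le2\kappa^5$ for all unit vectors $f,g\in L_0^2$. Summing over a basis of the range of~$\pi$ gives $\E\|\pi U\pi\|^2\le C\kappa$. By~\eqref{T1} for $U_1^\kappa$ and~$T$,
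$$
\|(1-\pi)U\|+\|(1-\pi)U^*\|\le C\kappa^{1/2}.
$$
Hence $\E\|U\|^2\le C\kappa\le\kappa^{1/2}$, uniformly in $u_0\in B$. The Markov property yields $\E\|U_{kn_*}^\kappa\|^2\le\kappa^{k/2}$. Since $\|U_t^\kappa\|$ is non-increasing in~$t$, this proves~\eqref{diss}. The almost sure bound follows from the Borel--Cantelli lemma.

\subsection{Lower bounds}
We prove Theorem~\ref{t2} by the classical method of perturbed test functions.

\smallskip
{\it Step~1: A function concentrated in the layer.} Near~$\Gamma$, the stream function of $\bar u$ is, up to a constant, $\beta(s)y^2+O(y^3)$, where $2\beta$ is the vorticity on~$\Gamma$. Set $Y=|\beta(s)|^{-1/2}/y$ if $\beta$ has no zeros, and $Y=1/y$ if $\beta\equiv0$. In both cases $\langle\bar u,\nabla\rangle Y=O(y)$.

Let $f=\phi(\delta Y)$, where $\phi\in C_0^\infty(1,2)$ is non-zero and $0\le\phi\le1$. Then $f$ is supported where $y\asymp\delta$, and its derivatives $\p_s^i(\delta\p_y)^jf$ are bounded uniformly in~$\delta$. Any $w\in\VV$ has the form $yw_1\p_s+y^2w_2\p_y$ with smooth $w_1,w_2$. Hence each application of $\langle w,\nabla\rangle$ gains a factor~$\delta$. Let $O(\delta^k)$ denote functions whose $L^q$ norm is at most $C\delta^{k+1/q}$. Then $\langle\bar u,\nabla\rangle f=O(\delta^2)$.

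\smallskip
{\it Step~2: The corrector.} Set $w=\int_0^1u(t)\dd t$ and $\bar w(u_0)=\E w$. By~(R) and~(W), the series $\chi(u_0)=\sum_{k\ge0}(\E\bar w(u_k)-\bar u)$ converges in each $C^m$, uniformly on~$B$. Its sum belongs to~$\VV$ and satisfies $\E(\chi(u_1)+w)=\chi(u_0)+\bar u$. Define $g(u)=f+\langle\chi(u),\nabla\rangle f$. Apply twice the identity
$$
g\circ\varphi_t=g+\int_0^t(\langle u(r),\nabla\rangle g)\circ\varphi_r\dd r .
$$
This gives $T^0g(u_1)=f+\langle\chi(u_1)+w,\nabla\rangle f+O(\delta^2)$, whence
$$
\E\,T^0g(u_1)=g(u_0)+O(\delta^2).
$$
For $\kappa=0$, we take $q=1$. For $\kappa>0$, we take $q=2$ and $\delta=\kappa^{1/4}$. In the latter case, the transported function vanishes near~$\p D$, so Duhamel's formula gives $\|(T-T^0)g\|\le C\kappa\|g\|_{H^2}\le C\delta^{2+1/2}$. Iterating, and using $g-f=O(\delta)$, we obtain in both cases
\begin{equation}\label{quasi}
\|\E(U_n^\kappa)^*f-f\|_q\le C(\delta+n\delta^2)\delta^{1/q}.
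\end{equation}

\smallskip
{\it Step~3: Conclusion.} For $\kappa=0$, we have $\langle\theta_0,f\rangle\ge c\delta$. Take $\delta$ to be a small multiple of $n^{-1/2}$ and $g_n=f$. Then~\eqref{quasi} gives $\E\langle\theta(n),g_n\rangle\ge cn^{-1/2}$.

For $\kappa>0$, subtract from $f$ its mean. This does not change the left-hand side of~\eqref{quasi}, and the resulting function has norm at least $c\delta^{1/2}$. Hence $\E\|U_n^\kappa\|\ge3/4$ for $n\le c\kappa^{-1/2}$.

\smallskip
{\it Step~4: Examples.} Let $\lambda_1$ be the first Stokes eigenvalue. Take a non-zero multiple $u^*$ of $\nabla^\bot d^2$ such that $\|\nabla u^*\|_\infty\le\nu\lambda_1/4$, and set $h=\langle u^*,\nabla\rangle u^*-\nu\Delta u^*$. The vorticity of $u^*$ has no zeros on~$\p D$.

Multiply the noise by a small number~$\epsilon$. By the energy inequality for $u-u^*$ and~(R), all trajectories starting in~$B$ satisfy $\|u(t)-u^*\|_{C^1}\le C\epsilon$ after a deterministic time. From then on $\|\nabla u\|_\infty\le\nu\lambda_1/2$, so two solutions with the same noise approach each other exponentially in~$H$. This gives the first part of~(W). The second follows from $\|\bar u-u^*\|_{C^1}\le C\epsilon$.

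\section{Controllability of the linearised problem}\label{s5}
\subsection{Reduction to unique continuation}
Let $\LL$ be the set of pointwise limits on~$\VV$ of bounded sequences of two-point functionals $\ell_n$ whose points $z_n$ converge to some $(x,x')\in\overline Z$. We call $x$ and $x'$ the {\it base points}. They may coincide, and they may lie on the wall.

\begin{proposition}\label{p-UC}
Let $u\in C^\infty([0,1]\times\overline D)$ take values in~$\VV$, and let $\psi_1\in H$ and $\ell\in\LL$. For smooth $\zeta$ supported in $[a,b]\times\overline D$, set
$$
\Lambda(\zeta)=\langle\psi_1,V\rangle+\ell(W),
$$
where $V,W$ are defined by~\eqref{lin} and~\eqref{VW}, with $v=0$ for $t\le a$. If $\Lambda$ vanishes on $C_0^\infty(Q,\R^2)$, then $\ell=0$ and $\psi_1=0$.
\end{proposition}

We first derive Proposition~\ref{p-control} from this result.

\smallskip
{\it Step~1: Approximate control.} We claim that for any $\e>0$ there is~$N$ such that, for all data in Proposition~\ref{p-control} and all~$\xi$, some $\alpha\in[-N,N]^N$ satisfies
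\begin{equation}\label{approx}
\|V(v_0,\alpha)\|\le\e,\qquad |(w_0+W(v_0,\alpha))(z)|_z\le\e.
\end{equation}
Suppose this fails for every $N=n$, with data depending on~$n$. By the Hahn--Banach theorem in $H\times T_{z_n}$, there are $\psi_n\in H$ and two-point functionals $\ell_n$ such that $\|\psi_n\|+\|\ell_n\|=1$ and
\begin{equation}\label{HB}
\langle\psi_n,V_n(v_0^n,0)\rangle+\ell_n\bigl(w_0^n+W_n(v_0^n,0)\bigr)\ge n\sum_{j\le n}|\Lambda_n(e_j)|+\e.
\end{equation}
The left-hand side is bounded. Using~(R), pass to a subsequence along which the velocities converge in $C^\infty([0,1]\times\overline D)$, $\psi_n$ converges weakly, $z_n$ converges, and $\ell_n$ converges pointwise. The limiting functional $\Lambda$ vanishes on every~$e_j$, and hence on $C_0^\infty(Q,\R^2)$ by~(D).

By Proposition~\ref{p-UC}, the limits of $\psi_n$ and $\ell_n$ are zero. Lemma~\ref{l-finite} then gives $\|\ell_n\|\to0$. The vectors $V_n(v_0^n,0)$ are precompact in~$H$, so the left-hand side of~\eqref{HB} tends to zero. This is a contradiction.

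\smallskip
{\it Step~2: Dependence on the noise.} By~(R) and~(D), for bounded~$\alpha$ the pair $(V,W)\in H\times C^7$ is continuous in~$\xi$ for the product topology, uniformly in all the data. Take a sufficiently fine smooth partition of unity on the cube, depending on finitely many coordinates. Choose $\alpha$ as in Step~1 at one point of each support, and form the convex combination. The resulting map $\alpha(\xi)$ satisfies~\eqref{approx} with $2\e$ in place of~$\e$. It is bounded, together with its first derivatives, by a constant depending only on~$\e$.

\smallskip
{\it Step~3: Exact control of the particles.} The space $T_z$ has dimension at most four. Choose in it an Auerbach basis, that is, a basis of unit vectors whose coordinate functionals have norm one. Apply Step~2 with $v_0=0$ and a fixed small~$\e$ to each basis vector. We obtain linear maps $M(\xi):T_z\to\R^{N_0}$ such that $f\mapsto W(0,Mf)(z)$ differs from the identity by at most $1/2$ in norm. Composing $M$ with the inverse of this operator gives an exact right inverse of $\alpha\mapsto W(0,\alpha)(z)$. By~(R), it is bounded together with its derivatives in each~$\xi_j$, uniformly in $u_0$, $z$, and~$\xi$.

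Now apply Step~2 to $(v_0,w_0)$ with a new~$\e$, and remove the error in~$T_z$ by means of the right inverse. This changes $V$ by at most $C_0\e$, where $C_0$ does not depend on the new~$\e$. If $(2+C_0)\e\le1/2$, we obtain~\eqref{control}.

\subsection{Structure of the limiting functionals}
Near a base point $x_*\in\p D$, we use the coordinates $(s,y)$. Near a base point $x_*\in D$, let $(s,y)$ be Cartesian coordinates centred at~$x_*$.

\begin{lemma}\label{l-limit}
Any $\ell\in\LL$ has the following properties.
\begin{itemize}
\item[\rm(i)] The value $\ell(w)$ depends only on the derivatives of~$w$ of order at most~$7$ at the base points. If $\ell\ne0$, then there is a base point~$x_*$ such that $\ell(\nabla^\bot\Psi_0)\ne0$ for some $\Psi_0$ with $\nabla^\bot\Psi_0\in\VV$ supported in an arbitrarily small neighbourhood of~$x_*$.
\item[\rm(ii)] $\ell(\nabla^\bot(y^4g))=0$ for any smooth $g$ supported near a base point.
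\end{itemize}
\end{lemma}
\begin{proof}
Clearly, $\ell$ annihilates fields vanishing near the base points. Hence, for $w=\nabla^\bot\Psi$, the value $\ell(w)$ is the sum over distinct base points of $\ell(\nabla^\bot(\chi_\e(\Psi-\Psi(x_*))))$, where $\chi_\e$ is a cut-off at scale~$\e$ around~$x_*$. If the $7$-jets of~$w$ vanish at the base points, these fields are $O(\e)$ in~$C^7$. This proves~(i).

To prove~(ii), we test $\ell_n$ on fields supported near~$x_*$ and omit the index~$n$. We assume that both points converge to~$x_*$. If only one does, we give the second point zero coefficients and place it at the first.

Suppose $x_*\in D$. Write
$$
\ell_n(w)=\langle P_1+P_2,w(x)\rangle+\langle P_2,w(x')-w(x)\rangle.
$$
Testing on fields that are affine near~$x_*$ shows that $|P_1+P_2|+|P_2||x-x'|$ is bounded. So $\ell(w)=0$ whenever $w$ and $\nabla w$ vanish at~$x_*$, and~(ii) follows.

Suppose $x_*\in\p D$. Label the points $(s_i,y_i)$ so that $r:=y_1-y_2\ge0$, and shift~$s$ so that $s_1=0$ and $s_2=\sigma$. There are numbers $\alpha_i,\beta_i$ such that
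$$
\ell_n(\nabla^\bot(y^2f))=\sum_{i=1,2}\bigl(\alpha_i(2f+y\p_yf)+\beta_i\p_sf\bigr)(s_i,y_i).
$$
Set $\gamma=\alpha_2\sigma$. Taking successively $f=1,\,y,\,s,\,s^2,\,sy$ near~$x_*$, we find that the quantities
\begin{equation}\label{five}
\alpha_1+\alpha_2,\quad \alpha_2r,\quad 2\gamma+\beta_1+\beta_2,\quad (\gamma+\beta_2)\sigma,\quad \gamma y_1-\beta_2r
\end{equation}
are bounded. For the last one, we used the second and third, noting that $\gamma r=\sigma\alpha_2r$ is bounded.

If $|\sigma|\le r$, then $\gamma$ is bounded, and hence so is $\beta_2r$. If $|\sigma|>r$, then $\beta_2r=(r/\sigma)(\gamma+\beta_2)\sigma-\gamma r$ is again bounded. By~\eqref{five}, in both cases
$$
\beta_2r,\qquad \gamma y_1,\qquad (\beta_1+\beta_2)y_1,\qquad \beta_2\sigma y_1
$$
are bounded. Now let $f=y^2g$. The functions $2f+y\p_yf$ and $\p_sf$ are $O(y_1^2)$ at the first point, and their increments between the two points are $O(y_1^2|\sigma|+y_1r)$. Therefore
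$$
|\ell_n(\nabla^\bot(y^4g))|\le C\bigl(|\alpha_1+\alpha_2|+|\beta_1+\beta_2|\bigr)y_1^2+C\bigl(|\alpha_2|+|\beta_2|\bigr)(y_1^2|\sigma|+y_1r).
$$
The right-hand side is $O(y_1)$ and tends to zero.
\end{proof}

\subsection{Application of the Fabre--Lebeau theorem}
We now prove Proposition~\ref{p-UC}. Let $X_i(t)$ be the images of the base points under~$\varphi_t$. Each curve either stays in~$D$ or is a fixed point of~$\p D$. By Lemma~\ref{l-limit}(i), there are smooth vector functions $c_{i\beta}$ such that
\begin{equation}\label{jets}
\ell(\varphi_t^*w)=\sum_i\sum_{|\beta|\le7}\langle c_{i\beta}(t),\p^\beta w(X_i(t))\rangle.
\end{equation}

{\it Step~1: Forces vanishing near the curves.} We claim that $\Lambda(\zeta)=0$ for any smooth $\zeta$ whose support lies in $(a,b)\times\overline D$ and does not meet the curves. Using a partition of unity in time, we reduce to the following situation. There are open intervals $I\Subset I_1\Subset(a,b)$, a time $t_*\in I$, and a small $r>0$ such that:
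\begin{itemize}
\item $|X_i(t)-X_i(t_*)|<r/2$ for $t\in I_1$;
\item the set $O$ obtained from $D$ by removing the closed discs of radius~$r$ centred at the points $X_i(t_*)$ is connected and meets~$\omega$;
\item $\zeta$ is supported in $I\times\overline O$.
\end{itemize}
Let $\mathcal O=(I_1\times D)\setminus(I\times O)$. For all smooth forces with this support, we have
\begin{equation}\label{weak}
|\Lambda(\zeta)|\le C\|v\|_{L^2(\mathcal O)}.
\end{equation}
Indeed, take $\chi\in C_0^\infty(I_1)$ equal to~$1$ near~$\bar I$. The solution vanishes before~$I$ and satisfies the homogeneous equation after~$I$. By parabolic smoothing, $\langle\psi_1,V\rangle$ and $\int(1-\chi)\ell(\varphi_t^*v)\dd t$ are bounded by the $L^2$ norm of~$v$ on $(I_1\setminus I)\times D$. The remaining integral is estimated by~\eqref{jets} and Lemma~\ref{l-local}, applied in tubes of radius $r/2$.

By~\eqref{weak} and the Riesz theorem, there is $G\in L^2(I_1\times D,\R^2)$, vanishing on $I\times O$, such that $\Lambda(\zeta)=\iint\langle G,v\rangle$. Let $(\psi,q)$ solve the dual problem
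\begin{equation}\label{dual}
-\p_t\psi-\nu\Delta\psi-\langle u,\nabla\rangle\psi+(\nabla u)^{\mathsf T}\psi+\nabla q=G,\quad\diver\psi=0,\quad\psi|_{\p D}=0,
\end{equation}
with zero data at the right end of~$I_1$. Then $\psi\in L^2(I_1,H^2)$, $q\in L^2(I_1,H^1)$, and $\Lambda(\zeta)=\iint\langle\psi,\zeta\rangle$ for the forces under consideration. The hypothesis on~$\Lambda$ gives $\psi=0$ on $I\times(\omega\cap O)$. By Theorem~\ref{t-FL}, $\psi=0$ on $I\times O$. This proves the claim.

The functional $\Lambda$ is continuous in the $C^\infty$ topology. Cutting off near the curves, we see that $\Lambda(\zeta)=0$ also when $\zeta$ is supported in $(a,b)\times\overline D$ and vanishes to infinite order on them.

\smallskip
{\it Step~2: The functional $\ell$ is zero.} Suppose not. Take $x_*$ and $\Psi_0$ as in Lemma~\ref{l-limit}(i), and $\vartheta\in C_0^\infty(a,b)$ with integral~$1$. We seek $v$ in the form
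$$
v(t)=\nabla^\bot(\Psi(t)\circ\varphi_t^{-1}),\qquad \Psi=\vartheta(t)\Psi_0+y^4g(t,s,y).
$$
The expression $(\curl Lv)\circ\varphi_t$ is a linear differential operator applied to~$\Psi$. It is the sum of a nowhere vanishing multiple of $\p_y^4\Psi$ and of terms with at most three derivatives in~$y$. Requiring it to vanish to infinite order at $y=0$ therefore determines the Taylor coefficients of~$g$ in~$y$ recursively. The recursion involves only differentiation in $t,s$ and multiplication by smooth functions, so it does not enlarge supports. By Borel's lemma, there is a smooth $g$ with these coefficients, supported in $\operatorname{supp}\vartheta$ times a small neighbourhood of~$x_*$. Then $v(t)\in\VV$, and $\curl Lv$ vanishes to infinite order at $X(t)=\varphi_t(x_*)$.

Extend $Lv$ smoothly across~$\p D$, preserving its support in time. Near the curve, define
$$
p(t,x)=-\int_0^1\bigl\langle (Lv)\bigl(t,X(t)+r(x-X(t))\bigr),x-X(t)\bigr\rangle\dd r ,
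$$
and cut this function off away from the curve. By the homotopy formula in Poincar\'e's lemma, $\zeta=Lv+\nabla p$ vanishes to infinite order at~$X(t)$. It also vanishes near the other curve, if there is one. Hence $\Lambda(\zeta)=0$ by Step~1. On the other hand, $v$ is the solution of~\eqref{lin} with this force, and $V=0$. By Lemma~\ref{l-limit}(ii),
$$
\Lambda(\zeta)=\int_0^1\ell(\nabla^\bot\Psi(t))\dd t=\ell(\nabla^\bot\Psi_0)\ne0.
$$
This contradiction shows that $\ell=0$.

\smallskip
{\it Step~3: The vector $\psi_1$ is zero.} We now have $\Lambda(\zeta)=\iint\langle\psi,\zeta\rangle$, where $\psi$ solves~\eqref{dual} with $G=0$ and $\psi(1-\tau)=\psi_1$. Thus $\psi=0$ on~$Q$, and Theorem~\ref{t-FL} gives $\psi=0$ on $(a,b)\times D$. Backward uniqueness for~\eqref{dual} (see~\cite{BT}) implies $\psi_1=0$. This completes the proof of Proposition~\ref{p-UC}.

\section{Appendix}
\subsection{Proof of Proposition~\ref{p-poinc}}\label{a1}
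{\it Step~1: Proof of~\eqref{P1}.} Let $M(x)=\|F(x,\cdot)\|_p$, a Lipschitz function. For $w\in\VV$, we have $\int_D\langle w(x'),\nabla_{x'}\rangle|F|^p\dd x'=0$. Adding this integral to $\langle w(x),\nabla\rangle M^p$ and using H\"older's inequality, we get, for almost every~$x$,
$$
|\langle w(x),\nabla M(x)\rangle|\le\|w\|_{C^7}\bigl\||\nabla F|_*(x,\cdot)\bigr\|_p .
$$
The field $w=\nabla^\bot(d^2\langle e,\cdot-x\rangle)$ equals $d(x)^2e^\bot$ at~$x$, for any unit vector~$e$. Hence $\|d^2\nabla M\|_p\le C[F]_p$.

Fix a small $r_0>0$, and let $\bar M$ be the mean of $M$ on~$D_{r_0}$. Then $\bar M\le C\|F\|_p$. Combine Poincar\'e's inequality on $D_{r_0}$ with Hardy's inequality along normals,
$$
\int_\delta^{2r_0}|f|^p\dd y\le p^p\int_\delta^{2r_0}|(y-\delta)f'|^p\dd y\qquad\text{if }f(2r_0)=0,
$$
applied to a cut-off of $M-\bar M$. This gives
$$
\|M-\bar M\|_{L^p(D_\delta)}\le C\|d\,\nabla M\|_{L^p(D_\delta)}\le C\delta^{-1}[F]_p ,
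$$
and~\eqref{P1} follows.

\smallskip
{\it Step~2: The interior.} Fix a small~$r$. Let $x\in D_{r/2}$ and $x'\in D$. Take $w=\nabla^\bot(\chi q)$, where $\chi\in C_0^\infty(D)$ equals~$1$ on $D_{r/4}$ and $q$ is a quadratic form in $\cdot-x'$ with bounded coefficients. Then $w(x')=0$, and $w(x)$ can be any vector of length $|x-x'|$. Hence
$$
|x-x'||\nabla_xF|\le C_r|\nabla F|_*.
$$
Next, we claim that, uniformly in~$x'$,
\begin{equation}\label{wP}
\inf_{c\in\R}\|f-c\|_{L^p(D_r)}\le C_r\bigl\||\cdot-x'|\nabla f\bigr\|_{L^p(D_{r/2})}.
\end{equation}
If the disc of radius $r/4$ centred at~$x'$ misses~$D_r$, this is Poincar\'e's inequality. Otherwise, the disc lies in $D_{r/2}$. Let $\chi_1$ be a cut-off supported in it and equal to~$1$ on the disc of radius $r/8$. Let $c_1$ be the mean of~$f$ on the annulus between the two discs. Apply Hardy's inequality $\|g\|_p\le\frac p2\||\cdot-x'|\nabla g\|_p$ to $g=\chi_1(f-c_1)$, and Poincar\'e's inequality to $f-g$. The terms containing $\nabla\chi_1$ are controlled by Poincar\'e's inequality on the annulus. This proves~\eqref{wP}.

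Since $F$ is centred,
$$
\Bigl|\int_{D_r}F\dd x\Bigr|=\Bigl|\int_{L_r}F\dd x\Bigr|\le Cr^{1-1/p}\|F(\cdot,x')\|_p.
$$
Combining these estimates and integrating in~$x'$, we obtain
$$
\|F\|_{L^p(D_r\times D)}\le C_r[F]_p+Cr^{1-1/p}\|F\|_p.
$$

{\it Step~3: Conclusion.} Add this inequality to~\eqref{P1}, and fix $r$ so small that
$$
\|F\|_{L^p(D_\delta\times D)}\le C\delta^{-1}[F]_p+\tfrac14\|F\|_p\qquad\text{for }\delta\le r.
$$
The same bound holds on $D\times D_\delta$. These two sets and $L_\delta\times L_\delta$ cover~$Z$, which proves~\eqref{P2}.

\subsection{Estimates for the advection--diffusion equation}\label{a2}
The operator $T$ resolves~\eqref{AD} on $[0,1]$ with the velocity $-u(1-t)$. Let $\theta$ be a solution with initial value~$f$. Since the velocity vanishes on~$\p D$, the usual energy estimates give
$$
\|f\|^2-\|\theta(1)\|^2=2\kappa\int_0^1\|\nabla\theta\|^2\dd t,\qquad \p_t\|\nabla\theta\|^2\le C\|\nabla\theta\|^2 .
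$$
These relations prove~\eqref{T1} for $T$ and $U_1^\kappa$. If $\theta^0$ is the solution with $\kappa=0$ and the same initial value, then
$$
\p_t\|\theta-\theta^0\|^2=-2\kappa\langle\nabla\theta,\nabla(\theta-\theta^0)\rangle\le\tfrac\kappa2\|\nabla\theta^0\|^2\le C\kappa\|\nabla f\|^2.
$$
By Duhamel's formula, a variation $v$ of the velocity changes $\theta(1)$ by at most $\|v\|_\infty\int_0^1\|\nabla\theta\|\dd t\le\kappa^{-1/2}\|v\|_\infty\|f\|$. The same formula shows that $T$ depends smoothly on the velocity. Together with~(R), this proves~\eqref{T2} for~$T$.

The estimates for $\bT$ follow by applying these bounds in each variable. Indeed, $\bT$ is the product of the commuting contractions $T\otimes1$ and $1\otimes T$, and $\bT-\bT^0=(T-T^0)\otimes T+T^0\otimes(T-T^0)$.

\subsection{A local estimate for the linearised system}
\begin{lemma}\label{l-local}
Let $X(t)$ be a smooth curve in~$D$ or a fixed point of~$\p D$. Let $v$ be a smooth solution of~\eqref{lin} with $\zeta=0$ in the tube $\mathcal T=\{(t,x)\in I_1\times D:|x-X(t)|<r\}$. Then, for $c\in C_0^\infty(I_1,\R^2)$ and $|\beta|\le7$,
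$$
\Bigl|\int_{I_1}\langle c(t),\p^\beta v(t,X(t))\rangle\dd t\Bigr|\le C\|v\|_{L^2(\mathcal T)},
$$
where $C$ does not depend on~$v$.
\end{lemma}
\begin{proof}
After decreasing~$r$ and translating by $X(t)$, the tube becomes $I_1\times B_r$, where $B_r$ is a disc or the intersection of a disc with~$D$. The equation takes the form $-\nu\Delta v+\nabla p=f$, where $f=-\p_tv+L_1v$ and $L_1$ is a first-order operator in~$x$ with smooth coefficients.

For $r'<r$ and $m\ge0$, the stationary Stokes system satisfies
$$
\|v\|_{H^{m+1}(B_{r'})}\le C\bigl(\|f\|_{H^{m-1}(B_r)}+\|v\|_{L^2(B_r)}\bigr),
$$
where $H^{-1}(B_r)$ means the dual of $H_0^1(B_r)$. This is the local estimate for the biharmonic equation with Dirichlet data~\cite{ADN}, applied to the stream function; for $m=0$, it is Caccioppoli's inequality. Apply it to the pairings of $v$ with an orthonormal basis of $H_0^{m+1}(I_1)$, and sum the squares. We obtain
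$$
\|v\|_{H^{-m-1}(I_1,H^{m+1}(B_{r'}))}\le C\|v\|_{H^{-m}(I_1,H^m(B_r))}.
$$
Nine iterations bound the norm of $v$ in $H^{-9}(I_1,H^9(B_{r/2}))$ by $C\|v\|_{L^2(\mathcal T)}$. It remains to use the embedding $H^9\subset C^7$.
\end{proof}

\subsection{Unique continuation theorem of Fabre--Lebeau}
We use the following special case of the results of~\cite{FL,F}, after reversing time.

\begin{theorem}\label{t-FL}
Let $O\subset\R^2$ be a connected open set, let $I$ be an open interval, and let the vector field $a$ and the matrix field $c$ be smooth on $\bar I\times O$. Suppose $\psi\in L^2(I,H^1_{\rm loc}(O))$ and $q\in L^2_{\rm loc}(I\times O)$ satisfy
$$
\p_t\psi-\nu\Delta\psi+\langle a,\nabla\rangle\psi+c\psi+\nabla q=0,\qquad\diver\psi=0.
$$
If $\psi=0$ on $I\times O'$ for a non-empty open set $O'\subset O$, then $\psi=0$ on $I\times O$.
\end{theorem}

\begin{thebibliography}{99}\small
\bibitem{ADN} S.~Agmon, A.~Douglis, L.~Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions.~I, {\it Comm. Pure Appl. Math.} 12 (1959).
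\bibitem{ACF} A.~Agresti, W.~Cooperman, P.~Flynn, Stability of negative-regularity mixing and applications to stochastic fluids, arXiv:2611.03519.
\bibitem{BCL} K.~Ball, E.~Carlen, E.~Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, {\it Invent. Math.} 115 (1994).
\bibitem{BT} C.~Bardos, L.~Tartar, Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines, {\it Arch. Rational Mech. Anal.} 50 (1973).
\bibitem{BE} F.~Baudoin, N.~Eldredge, Transportation inequalities for Markov kernels and their applications, {\it Electron. J. Probab.} 26 (2021).
\bibitem{BBPS1} J.~Bedrossian, A.~Blumenthal, S.~Punshon-Smith, Almost-sure exponential mixing of passive scalars by the stochastic Navier--Stokes equations, {\it Ann. Probab.} 50 (2022).
\bibitem{BBPS2} J.~Bedrossian, A.~Blumenthal, S.~Punshon-Smith, Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes, {\it Probab. Theory Related Fields} 179 (2021).
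\bibitem{CL} M.~Chertkov, V.~Lebedev, Decay of scalar turbulence revisited, {\it Phys. Rev. Lett.} 90 (2003).
\bibitem{CR} W.~Cooperman, K.~Rowan, Exponential scalar mixing for the 2D Navier--Stokes equations with degenerate stochastic forcing, arXiv:2408.02459.
\bibitem{CDE} M.~Coti Zelati, M.~Delgadino, T.~Elgindi, On the relation between enhanced dissipation timescales and mixing rates, {\it Comm. Pure Appl. Math.} 73 (2020).
\bibitem{DKK} D.~Dolgopyat, V.~Kaloshin, L.~Koralov, Sample path properties of the stochastic flows, {\it Ann. Probab.} 32 (2004).
\bibitem{F} C.~Fabre, Uniqueness results for Stokes equations and their consequences in linear and nonlinear control problems, {\it ESAIM Control Optim. Calc. Var.} 1 (1996), 267--302.
\bibitem{FL} C.~Fabre, G.~Lebeau, Prolongement unique des solutions de l'\'equation de Stokes, {\it Comm. Partial Differential Equations} 21 (1996).
\bibitem{FS} J.~F\"oldes, A.~Shirikyan, Rayleigh--B\'enard convection with stochastic forcing localised near the bottom, arXiv preprint (2021).
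\bibitem{G} E.~Gouillart et al., Walls inhibit chaotic mixing, {\it Phys. Rev. Lett.} 99 (2007).
\bibitem{HM} M.~Hairer, J.~Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, {\it Ann. of Math.} 164 (2006).
\bibitem{KNS} S.~Kuksin, V.~Nersesyan, A.~Shirikyan, Exponential mixing for a class of dissipative PDEs with bounded degenerate noise, {\it Geom. Funct. Anal.} 30 (2020).
\bibitem{LT} V.~Lebedev, K.~Turitsyn, Passive scalar evolution in peripheral regions, {\it Phys. Rev. E} 69 (2004).
\bibitem{LXZ} Z.~Liu, S.~Xiang, Z.~Zhang, Exponential mixing for the stochastic Navier--Stokes equation with localized noise, arXiv:2608.28964.
\bibitem{NFS} V.~Navarro-Fern\'andez, C.~Seis, Exponential mixing by random cellular flows, arXiv preprint (2025).
\bibitem{NZZ} V.~Nersesyan, D.~Zhang, C.~Zhou, On the chaotic behavior of the Lagrangian flow of the 2D Navier--Stokes system with bounded degenerate noise, arXiv:2406.17612.
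\bibitem{RW} M.~R\"ockner, F.-Y.~Wang, Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups, {\it J. Funct. Anal.} 185 (2001).
\bibitem{SH} H.~Salman, P.~Haynes, A numerical study of passive scalar evolution in peripheral regions, {\it Phys. Fluids} 19 (2007).
\bibitem{Sh} A.~Shirikyan, Control and mixing for 2D Navier--Stokes equations with space-time localised noise, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 253--280.
\bibitem{T} R.~Temam, Behaviour at time $t=0$ of the solutions of semi-linear evolution equations, {\it J. Differential Equations} 43 (1982).
\end{thebibliography}
\end{document}
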